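\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}

\begin{document}
\title[The critical exponent for periodic torus orbits]{Distribution of individual periodic torus orbits: the critical exponent}
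\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how large a single periodic orbit of the diagonal group on $\PGL_n(\Z)\backslash\PGL_n(\R)$ must be, in terms of its discriminant $D$, to be uniformly distributed. For every sufficiently large prime $n$ the critical volume is $D^{(n-1)/2n}$: any larger exponent forces equidistribution, and any smaller one allows escape of mass. For every odd prime $n$ we obtain an explicit exponent below $1/2$. On the generalized Riemann hypothesis that exponent is always the critical one, so that for cubic fields the answer is $1/3$.

The proof combines the recently established zero-free half-plane for Dedekind zeta functions, measure classification, and an extremal argument on $p$-adic lattices.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical perspective}
Duke's theorem \cite{Duke}, which grew out of the work of Linnik and Skubenko, says that the closed geodesics of a given large discriminant, taken together, fill the modular surface evenly. In higher rank one considers the space $X_n=\PGL_n(\Z)\backslash\PGL_n(\R)$ of lattices of covolume one, and the compact orbits on it of the diagonal group $H$. These orbits come in packets, and a packet of discriminant $D$ has volume $D^{1/2+o(1)}$. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite[Theorem 1.4]{ELMV3} proved that packets become uniformly distributed when $n=3$.

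A single orbit need not be well distributed. The same authors conjectured that volume at least $D^\alpha$, for any $\alpha>0$, is enough to restore good behaviour \cite[Conjecture 1.11]{ELMV1}. For $n=3$ they observed that a subconvex bound, then unavailable, would give some $\alpha<1/2$. They also suggested that the generalized Riemann hypothesis (GRH) and a finer local analysis would give $\alpha=1/4$ \cite[\S1.6.2]{ELMV3}. Solan and Yifrach \cite[Remark 1.6]{SY} later pointed out that mass can escape for some $\alpha>0$. So there is a positive critical exponent, and our aim is to find it.

\subsection{Statement of results}
A compact $H$-orbit is the orbit of a lattice $L$ in a totally real field $K$ of degree $n$, with $K\otimes\R$ identified with $\R^n$. Let $O(L)=\{x\in K:xL\subset L\}$. Up to bounded factors, the discriminant and volume of the orbit are the discriminant and regulator of $O(L)$. We take $\disc\, O(L)$ as the definition of the former.

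The packet of $L$ is a principal homogeneous space for $\Pic(O(L))$. A \emph{sub-packet of index $m$} is the part of a packet swept out by a subgroup of index $m$. Packets and single orbits are the two extreme cases. We write $\mu_Y$ for the natural probability measure on a sub-packet $Y$.

We use the following theorem as a black box. It is the extension by Cureton and Thorner \cite[Theorem 1.1]{CT} of the quasi-Riemann hypothesis proved in \cite{QRH}; see also \cite{Liu}. It is our only input that so far exists only in preprint form.

\begin{Theorem}\label{qrh}
There is $\delta\in(0,1/2]$ such that no Dedekind zeta function of a number field vanishes in $\Re s>1-\delta$.
\end{Theorem}

Fix any $\delta$ with this property. GRH is the assertion that $\delta=1/2$ is allowed. Put
$$\kappa_3=\min\Bigl(\frac13,\delta\Bigr),\qquad \kappa_n=\min\Bigl(\frac1n,\frac{n\delta}{2(n-1)}\Bigr)\ \ (n\ge4),\qquad \alpha_n=\frac{1-\kappa_n}2 .$$

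\begin{Theorem}\label{main}
Let $n\ge3$ and $\alpha>\alpha_n$. Let $Y_i\subset X_n$ be compact $H$-orbits, or more generally sub-packets, with
$$\disc(Y_i)\to\infty,\qquad \vol(Y_i)\ge\disc(Y_i)^\alpha .$$
Then:
\begin{enumerate}
\item every weak$^*$ limit $\mu$ of the $\mu_{Y_i}$ is a probability measure;
\item almost every ergodic component of $\mu$ is the invariant measure on a periodic orbit of a reductive group strictly containing $H$;
\item if $n$ is prime, the $Y_i$ become uniformly distributed in $X_n$.
\end{enumerate}
If the underlying lattices $L$ are invertible $O(L)$-ideals, it is enough that $\alpha>\frac12-\frac12\min(\frac1n,\delta)$.
\end{Theorem}

\begin{Theorem}\label{counter}
Let $n\ge3$ and $\alpha<\frac{n-1}{2n}$. There are compact $H$-orbits $Y_i\subset X_n$, attached to invertible ideals, with $\disc(Y_i)\to\infty$ and $\vol(Y_i)\ge\disc(Y_i)^\alpha$, such that no weak$^*$ limit of the $\mu_{Y_i}$ is a probability measure.
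\end{Theorem}

Since $\kappa_n=1/n$ when $n\ge2/\delta-1$, the two theorems meet.

\begin{Corollary}\label{threshold}
For every prime $n\ge2/\delta-1$, the critical exponent for equidistribution of individual compact $H$-orbits in $X_n$ is exactly $\frac{n-1}{2n}$. For every $n\ge 2/\delta-1$, prime or not, this is the critical exponent for non-escape of mass. On GRH this range is $n\ge3$.
\end{Corollary}

To illustrate, take $\delta=1/8$, which corresponds to the half-plane $\Re s>7/8$ of \cite{QRH}. Then the exponent is optimal for $n\ge15$, and for $n\ge8$ in the case of invertible ideals; and every sequence of cubic orbits of volume at least $D^{7/16+\eps}$ equidistributes. Theorem \ref{counter} does not use Theorem \ref{qrh}. It shows that the value $1/4$ suggested for $n=3$ is too small once non-maximal orders are allowed.

\subsection{About the proof}
For a Schwartz function $F$ on $\R^n$ let $E_F(x)=\sum_{v\in x-\{0\}}F(v)$. As in \cite{ELMV3}, measure classification reduces Theorem \ref{main} to Siegel's formula for the measures $\mu_{Y_i}$. Our main work is the following estimate.

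\begin{Theorem}\label{siegel}
Let $n\ge3$ and $0<\kappa<\kappa_n$. For every sub-packet $Y$ of discriminant $D$ and index $m$,
$$\Bigl|\mu_Y(E_F)-\int_{\R^n}F\Bigr|\ll_{F,\kappa}\bigl(mD^{-\kappa/2}\bigr)^{\frac n{2(n-1)}}.$$
\end{Theorem}

\subsection{Scope of the method}
One would like to have Corollary \ref{threshold} for all $n\ge3$ without GRH, and we fall short of this. For the smallest $n$ the method needs a wide half-plane, for instance $\delta=1/3$ when $n=3$. We do not treat the critical exponent itself, and we obtain no rate for general test functions. For composite $n$ we cannot exclude the intermediate measures in (2), because the averages of the $E_F$ do not distinguish them from Haar measure.

\subsection{Connection to existing work}
Equidistribution of whole packets has recently been extended to every prime degree \cite{OP}, and to classes of primitive quartic and sextic packets \cite{OQ}. For prime $n$, Theorem \ref{main} contains the equidistribution of packets as the case $m=1$, though it uses a deeper analytic input. For $n=2$, sparse equidistribution with some $\alpha<1/2$ follows from the work of Harcos and Michel \cite{HM}.

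Theorem \ref{qrh} implies subconvexity, so \emph{some} exponent below $1/2$ can now be extracted from \cite{ELMV3}. What is new here is the optimal exponent, for lattices of arbitrary local type. The use of Hecke's formula and the passage from Theorem \ref{siegel} to Theorem \ref{main} are taken from \cite{ELMV3}. The examples of Theorem \ref{counter} start from fields with very small units, of the kind used to produce escape of mass in \cite{ELMV1} and, following Cassels, by Shapira \cite{Sh}.

\subsection{Organization of the paper}
In \S\ref{overview} we explain the argument informally. In \S\ref{notation} we fix notation. In \S\ref{local} we bound character sums over $p$-adic lattices. In \S\ref{eis} we express averages of Eisenstein series through $L$-functions. In \S\ref{core} we prove Theorem \ref{siegel}, and in \S\ref{proofs} Theorems \ref{main} and \ref{counter}. Appendix \ref{app} recalls the bounds for $L$-functions that we need.

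\section{An overview of the proof}\label{overview}

This section is motivation only.

\subsection{Where the exponent comes from}
Let $K$ have discriminant $D_K$ and a tiny regulator. The lattice $\Z+q\OO_K$ has discriminant $D=D_Kq^{2(n-1)}$, and its orbit can have volume about $q^{n-1}$. It contains $qu$ for every unit $u$. After rescaling to covolume one, these vectors have norm $q/\sqrt{D_K}$. So mass escapes until $q$ reaches $\sqrt{D_K}$, and at that point the volume is $D^{(n-1)/2n}$.

\subsection{Why general lattices are harder}
The error in Siegel's formula is a sum, over $m$ Hecke characters, of $L$-values multiplied by local integrals. For invertible ideals it suffices to bound each term separately. For other lattices the local integrals can be too large for this to give the optimal exponent.

We therefore allow both the lattice and the subgroup to vary, and pick a pair for which the desired estimate is worst. This choice has two consequences. First, a character whose contribution is inherited from a distant lattice is negligible. The remaining characters give genuine Gauss and Weil sums. Second, the short vectors do not accumulate in any proper sublattice. A sampling argument then bounds the error by the size of one layer of a filtration of the lattice. These two bounds, together with an inequality from the geometry of numbers, give the optimal exponent.

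\section{Notation}\label{notation}

\subsection{Conventions}
Until the end of \S\ref{core} we fix $n\ge3$, a number $0<\kappa<\kappa_n$, and a lattice $L_0\subset K$ with $\disc\,O(L_0)=D=D_Kf_0^2$. We may assume $D$ large. Put
$$\lambda=\kappa\ \ (n=3),\qquad \lambda=\frac{2(n-1)}n\kappa\ \ (n\ge4),\qquad \gamma=\frac{1-n\kappa}2 .$$
Then $\kappa\le\lambda<\min(\delta,2/n)$ and $\gamma>0$.

We write $U\lesssim W$ if $U\ll_\eps D^\eps W$ for every $\eps>0$. Implied constants may depend on $n$, $\kappa$, the test functions, and a small parameter $\eta>0$. Constants in exponents such as $D^{O(\eta)}$ do not depend on $\eta$.

Let $S$ be the set of primes dividing $D$. Put $\Z_S=\prod_{p\in S}\Z_p$ and $A=\prod_{p\in S}K\otimes\Q_p$. Let $\OO$ be the maximal order of $A$, and give it volume one. An \emph{ideal} is an ideal of finite index in $\OO$. For fixed $C,\sigma>0$ we have $C^{|S|}\lesssim1$, and hence
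\begin{equation}\label{smooth}
\sum_{\fb}\N\fb^{-\sigma}\lesssim1,\qquad \sum_{a}a^{-\sigma}\lesssim1,
\end{equation}
where $\fb$ runs over ideals and $a$ over integers composed of primes in $S$. In particular there are $\lesssim1$ ideals of norm $D^{O(1)}$. An order $R\subset A$ has at most $n$ maximal ideals above each prime, so $\vol(R^\times)\gtrsim\vol(R)$.

\subsection{Sub-packets}
Let $C_K$ be the id\`ele class group. A superscript $1$ denotes the elements of norm one. For $t\in C_K$, let $x_L(t)\in X_n$ be the rescaling of the lattice $t_\infty\cdot(t_f^{-1}L)\subset\R^n$.

Let $B\subset C_K$ be an open subgroup containing $K_\infty^\times$, and let $m(B)$ be its index. Let $\mu_{L,B,t}$ be the image of the Haar probability measure of $B^1$ under $g\mapsto x_L(tg)$. A sub-packet $Y$ through $L_0$ has $\mu_Y=\mu_{L_0,B_0,1}$ for some $B_0$ containing $K_\infty^\times\widehat{O(L_0)}{}^\times$. By \cite[Theorem 4.8]{ELMV3},
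\begin{equation}\label{volume}
m(B_0)\,\vol(Y)\lesssim D^{1/2}.
\end{equation}
We fix $B_0$, and $B$ always denotes a subgroup containing it. The group $B^\perp$ of characters of $C_K/B$ consists of characters of finite order, trivial at infinity, with conductor dividing $f_0$.

\section{Local theory of lattices}\label{local}

\subsection{Invariants}
A \emph{lattice in $A$} is a compact open subgroup $\Lambda$. Let $O(\Lambda)$ be its multiplier ring and $f(\Lambda)=[\OO:O(\Lambda)]$. The trace dual $\Lambda^\vee$ has the same multiplier ring.

Call $\Lambda$ \emph{normalized} if $\OO\Lambda=\OO$. Every lattice has a normalized multiple under $A^\times$. For normalized $\Lambda$, let $b(\Lambda)$ be the order and $c=c(\Lambda)$ the exponent of $\OO/\Lambda$. For $q\mid c$ put
$$j(\Lambda,q)=[\Lambda+(c/q)\OO:\Lambda]\le q^n,\qquad j(\Lambda)=j(\Lambda,\rad\,c).$$
The numbers $f,b,c,j$ are products of local factors, and we use the same letters for lattices in $K\otimes\Q_p$.

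\begin{Lemma}\label{elem}
\begin{enumerate}
\item If $\Lambda'\subset\Lambda$ has index $a$, then $a^{1-n}\le f(\Lambda')/f(\Lambda)\le a^{n-1}$.
\item If $\Lambda$ is normalized, then $[\Lambda:\Lambda\cap\fb]\ge\N\fb^{1/n}$ for every ideal $\fb$.
\item If $\Lambda$ is normalized, then $c\le f\le c^{n-1}$ and $b\le c^n$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If $R$ is either multiplier ring, the other contains $\Z_S+aR$, which has index $a^{n-1}$ in $R$. (2) If $a$ is the index, then $a\OO=a\OO\Lambda\subset\fb$. (3) We have $f\OO=f\OO\Lambda\subset\Lambda$ and $O(\Lambda)\supset\Z_S+c\OO$.
\end{proof}

\subsection{Character sums}
For a lattice $M\subset\OO$ and a character $\chi$ of $\OO^\times$, put
$$G(M,\chi)=\frac1{\vol(M)}\int_{M\cap\OO^\times}\chi(y)\,dy .$$
This is again a product of local factors. In the rest of this section we work at one prime $p$.

\begin{Lemma}\label{weil}
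Let $1\in M\subset\OO_p$, and let $R$ be the ring generated by $M$. If $\chi$ is nontrivial on $R^\times$, then $G(M,\chi)\ll_np^{-1/2}$.
\end{Lemma}
\begin{proof}
We may assume $p>n$. Extend $\chi$ by zero to the non-units. Then $G(M,\chi)$ is the mean over $z\in M$ of $g(z)=\int_{\Z_p}\chi(z+x)\,dx$. It suffices to show $g(z)\ll p^{-1/2}$ for \emph{most} $z$, meaning all but a proportion $O_n(1/p)$. A nonzero polynomial of bounded degree on $M/pM$ is nonzero at most $z$.

The algebra $\bar R=R/pR$ has dimension $n$, so it is spanned by products of $n-1$ elements of $M$. By polarization it is spanned by the $z^k$ with $z\in M$ and $k<n$.

Suppose first that $\chi$ is nontrivial on $1+p^iR$ for some $i\ge1$, and take $i$ maximal. Then $\chi(1+p^ir)=e(\psi(r)/p)$ for a nonzero linear form $\psi$ on $\bar R$. For most $z$, some $\psi(z^k)$ is nonzero. The rational function $x\mapsto\psi((z+x)^{-1})$ is then nonzero, as its expansion at infinity shows, and it has fewer than $n$ zeros in $\Fp$. Averaging over the shifts of $x$ by $p^i\Z_p$ shows that only these residue classes contribute. So $|g(z)|\le n/p$.

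Otherwise $\chi$ is a nontrivial character of $\bar R^\times$. Write $\bar R=R_0\oplus N$, with $R_0$ \'etale and $N$ the nilradical, and correspondingly $z=z_0+z_N$. Both parts lie in $\Fp[z]$. Distinct homomorphisms $R_0\to\overline{\mathbb F}_p$ differ on $M$. So for most $z$ the element $z_0$ generates $R_0$, and $\Fp[z]\supset R_0$.

We claim that $\chi$ is nontrivial on $\Fp[z]^\times$ for most $z$. This is now clear if $\chi$ is nontrivial on $R_0^\times$. If it is not, then $\chi(\exp y)=e(\psi(y)/p)$ for a nonzero linear form $\psi$ on $N$. The elements $rz_N^k$, with $r\in R_0$, $z\in M$ and $1\le k<n$, span $N$. Hence there are $r$ and $k$ such that $\psi(rz_N^k)\ne0$ for most $z$, and the claim follows.

For such $z$, $\chi$ defines a nontrivial Dirichlet character of $\Fp[T]$ modulo the minimal polynomial of $z$. Weil's theorem \cite[Chapters 4 and 9]{Rosen} gives $|\sum_{x\in\Fp}\chi(z+x)|\le(n-1)\sqrt p$.
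\end{proof}

\begin{Proposition}[Local bound]\label{localbound}
Let $M\subset\OO_p$ be a lattice containing a unit $y$ and the conductor $\fc$ of $\chi$. Let $R$ be the ring generated by $y^{-1}M$. Suppose that $M=yR$, or that $\chi$ is nontrivial on $R^\times$. Then
$$|G(M,\chi)|\,b(M)^{-\lambda}\ll_n f(M)^{-\kappa}j(M)^{\kappa-\lambda}.$$
\end{Proposition}
\begin{proof}
We may take $y=1$, and we drop $M$ and $\chi$ from the notation. If $M=R$, then $f=b\ge j$, and $|G|\le1$ suffices. So let $\chi$ be nontrivial on $R^\times$, and assume $G\ne0$.

If $M$ contains an ideal $\fc'$, then the units congruent to $1$ modulo $\fc'$ preserve $M$, so $\chi$ is trivial on them. Thus $\fc$ is the largest ideal in $M$. Write $c=p^e$, where $e\ge1$, and define the integer $w$ by $\N\fc=b^2p^w$. Then $[M:\fc]=bp^w$ and $\N\fc\le p^{ne}$.

Expand the indicator function of $M/\fc$ in additive characters of $\OO_p/\fc$. Each Gauss sum of the primitive character $\chi$ has modulus at most $\N\fc^{1/2}$. Together with Lemma \ref{weil}, this gives
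\begin{equation}\label{gauss}
|G|\le p^{-w/2},\qquad |G|\ll p^{-1/2}.
\end{equation}

Let $n\ge4$. As $O(M)\supset\Z_p+\fc$, we have $f\le\N\fc/p^e\le\N\fc^{1-1/n}$. Hence $f^\kappa\le b^\lambda p^{w\lambda/2}$, and it remains to show that
$$|G|\,p^{w\lambda/2}j^{\lambda-\kappa}\ll1.$$
The indices $[M+p^i\OO_p:M+p^{i+1}\OO_p]$, for $0\le i<e$, are non-increasing and have product $b$. The last one is $j$, so $j\le b^{1/e}\le p^{n/2-w/(2e)}$. Also
$$\tfrac n2(\lambda-\kappa)=\tfrac{n-2}2\kappa\le\tfrac12-\tfrac1n\le\tfrac{1-\lambda}2.$$
If $w\ge1$, then $p^{w\lambda/2}j^{\lambda-\kappa}\le p^{w\lambda/2+(1-\lambda)/2}\le p^{w/2}$. If $w\le0$, then $j\le p^{(n-w)/2}$ and $p^{w\lambda/2}j^{\lambda-\kappa}\le p^{w\kappa/2+1/2}\le p^{1/2}$. In both cases \eqref{gauss} concludes.

Let $n=3$. We need $|G|\le(b/f)^\kappa$. We use the classical fact that $M$ or $M^\vee$ is cyclic over $O=O(M)$. To see it, note that $O/pO$ acts faithfully on $\bar M=M/pM$, and both have dimension three. If $O/pO$ is Gorenstein, a faithful module contains a free one, so $M$ is cyclic. Otherwise $O/pO=\Fp\oplus\mathfrak m$ with $\mathfrak m^2=0$. If $\dim\mathfrak m\bar M=2$, then $M$ is cyclic. If $\dim\mathfrak m\bar M=1$, faithfulness makes the socle of $\bar M$ a line, and $M^\vee$ is cyclic.

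If $M$ is cyclic, then $f=b$. If $M^\vee$ is cyclic, then $f=[\OO_pM^\vee:M^\vee]=[M:\fc]=bp^w$, and $|G|\le\min(1,p^{-w/2})\le p^{-w\kappa}$.
\end{proof}

\section{Eisenstein series: averages over sub-packets}\label{eis}

\subsection{The normalized error}
For $x\in X_n$ and $V>0$ put
$$\Theta_F(x,V)=V^{-1/2}\Bigl(\sum_{v\in x-\{0\}}F(V^{-1/n}v)-V\int F\Bigr).$$
Poisson summation gives $\Theta_F(x,V)=\Theta_{\hat F}(x^*,1/V)$, where $x^*$ is the dual lattice. Let $r_1(x)\le\dots\le r_n(x)$ be the successive minima, and put
$$h(x)=\max\bigl(r_1(x)^{-n},r_1(x^*)^{-n}\bigr)\gg1.$$

\begin{Lemma}\label{geom}
We have $\Theta_F(x,V)\ll_Fh(x)^{1/2}$, uniformly in $V$.
\end{Lemma}
\begin{proof}
By duality assume $V\le1$. Minkowski's second theorem and the transference bound $r_n(x)r_1(x^*)\ll1$ give $(r_1\cdots r_k)^{-1}\ll h^{\min(k,n-k)/n}$. There are no nonzero vectors of length at most $r$ unless $r^nh\ge1$. In that case their number is
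$$\ll\max_{1\le k\le n}\frac{r^k}{r_1\cdots r_k}\ll\max_{0\le\rho\le1}r^{n\rho}h^{\min(\rho,1-\rho)}\ll(r^nh)^{1/2}+r^n.$$
Summing over $r=2^iV^{1/n}$ gives $\sum_{v\ne0}|F(V^{-1/n}v)|\ll(Vh)^{1/2}+V$.
\end{proof}

\subsection{Hecke's formula}
Let $\varphi$ be a locally constant function of compact support on $A$. Let $\Phi$ be the function on the ad\`eles of $K$ which is $F$ at infinity, $\varphi$ at $S$, and the indicator function of the integers elsewhere. Define
\begin{align*}
I(\varphi;F,t)&=\int_{B^1}\sum_{v\in K^\times}\Phi(vtg)\,dg,\\
P(\varphi;F,t)&=|t|^{1/2}D_K^{1/4}\Bigl(I(\varphi;F,t)-|t|^{-1}D_K^{-1/2}\int F\int\varphi\Bigr).
\end{align*}
For a lattice $\Lambda\subset A$, let $L_\Lambda\subset K$ be the lattice equal to $\Lambda$ at $S$ and to $\OO_K$ elsewhere. Put
$$\varphi_\Lambda=\vol(\Lambda)^{-1/2}1_\Lambda,\qquad V(\Lambda,t)=\frac{\vol(\Lambda)}{|t|\sqrt{D_K}}.$$
The lattice $t_\infty\cdot(t_f^{-1}L_\Lambda)$ has covolume $1/V(\Lambda,t)$. Therefore
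\begin{equation}\label{meaning}
P(\varphi_\Lambda;F,t)=\int\Theta_F\bigl(x,V(\Lambda,t)\bigr)\,d\mu_{L_\Lambda,B,t}(x).
\end{equation}
Multiplying $t_\infty$ by a positive scalar changes $V$ at will and does not change the measure.

Mellin inversion and Tate's thesis \cite{Tate} express $I$ as an integral over $\Re s=2$. Move the contour to $\Re s=\sigma\in(1/2,1)$. The pole of the trivial character gives the term subtracted in $P$. We obtain $P=\sum_{\chi\in B^\perp}P_\chi$, where
$$P_\chi(\varphi;F,t)=\frac{\bar\chi(t)}{\rho_S D_K^{1/4}}\int_{(\sigma)}\tilde F(s)\,Z(\varphi,\chi,s)\,L^S(s,\chi)\,|t|^{1/2-s}\frac{ds}{2\pi i}.$$
Here $L^S$ omits the Euler factors above $S$, $\rho_S$ is the residue of $\zeta_K^S$ at $1$, and
$$\tilde F(s)=\int_{\R^n}F(y)|y_1\cdots y_n|^{s-1}dy,\qquad Z(\varphi,\chi,s)=\int_A\varphi(y)\chi(y)|y|^{s-1}dy.$$
For $\beta\in A^\times$ and $\varphi^\beta(y)=|\beta|^{-1/2}\varphi(y/\beta)$, we have
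$$P_\chi(\varphi^\beta;F,t)=P_\chi(\varphi;F,t/\beta),\qquad (\varphi_\Lambda)^\beta=\varphi_{\beta\Lambda}.$$

The function $\tilde F$ decays rapidly on vertical lines. So Lemma \ref{lindelof} gives, for fixed $0<\tau<\delta$ and any lattice $\Lambda$,
\begin{equation}\label{termwise}
|P_\chi(\varphi;F,t)|\lesssim V(\Lambda,t)^{\frac12-\tau}D_K^{-\tau/2}\vol(\Lambda)^{\tau-\frac12}\sup_{\Re s=1-\tau}|Z(\varphi,\chi,s)|.
\end{equation}

\begin{Lemma}\label{apriori}
Fix $0<\tau<\min(1/n,\delta)$. Uniformly over normalized $\Lambda$,
$$|P(\varphi_\Lambda;F,t)|\lesssim m(B)\,V(\Lambda,t)^{\frac12-\tau}\bigl(b(\Lambda)\sqrt{D_K}\bigr)^{-\tau}.$$
\end{Lemma}
\begin{proof}
Sort $y\in\Lambda$ by the ideal $\fb=y\OO$. By Lemma \ref{elem}(2) and \eqref{smooth},
$$\int_\Lambda|y|^{-\tau}dy\le\vol(\Lambda)\sum_\fb\N\fb^{\tau-1/n}\lesssim\vol(\Lambda).$$
Now sum \eqref{termwise} over $\chi$.
\end{proof}

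\section{Eisenstein series: the main estimate}\label{core}

Fix a finite set $\mathcal F$ of Schwartz functions which is closed under the Fourier transform and contains the given test function and the Gaussian $F_0(y)=e^{-\pi|y|^2}$. Put
$$\E(\Lambda,B)=\sup_{F\in\mathcal F,\ t\in C_K}|P(\varphi_\Lambda;F,t)|.$$
This is unchanged when $\Lambda$ is multiplied by an element of $A^\times$. Since $S$ contains the ramified primes, the dual of $L_\Lambda$ is $L_{\Lambda^\vee}$. Hence
$$P(\varphi_\Lambda;F,t)=P(\varphi_{\Lambda^\vee};\hat F,t^{-1}),\qquad V(\Lambda^\vee,t^{-1})=V(\Lambda,t)^{-1}.$$
So $\E(\Lambda^\vee,B)=\E(\Lambda,B)$. Applying Lemma \ref{apriori} on the side where $V\le1$, we get $\E(\Lambda,B)\lesssim m(B)$, uniformly in $\Lambda$.

\begin{Proposition}\label{key}
Put $\theta=2(n-1)/n$ and $W(f)=\min(f,f_0^2/f)^\kappa$. For all lattices $\Lambda\subset A$ and all $B\supset B_0$,
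$$\Psi(\Lambda,B):=\frac{\E(\Lambda,B)^\theta\,W(f(\Lambda))}{m(B)}\lesssim D_K^{-\kappa/2}.$$
\end{Proposition}

This implies Theorem \ref{siegel}. Indeed, let $\Lambda_0$ be the closure of $L_0$ in $A$. Then $f(\Lambda_0)=f_0$, and $L_0$ is an id\`elic multiple of $L_{\Lambda_0}$. By \eqref{meaning} with $V=1$, the error in Theorem \ref{siegel} is at most
$$\E(\Lambda_0,B_0)\lesssim\bigl(m(B_0)D^{-\kappa/2}\bigr)^{1/\theta}.$$
The factor $D^\eps$ is removed by increasing $\kappa$ slightly. The rest of this section proves the proposition.

\subsection{An extremal pair}
We have $\Psi(\Lambda,B)\le D^{O(1)}f(\Lambda)^{-\kappa}$, so $\sup\Psi$ is finite. We may assume that it exceeds $D_K^{-\kappa/2}$. Fix a pair with $\Psi(\Lambda,B)\ge\frac12\sup\Psi$, and write $\E$, $f$, $m$ for its invariants. Then $f\le D^{O(1)}$. It suffices to prove, for every small $\eta>0$, that
\begin{equation}\label{goal}
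\E^\theta\lesssim D^{O(\sqrt\eta)}Q,\qquad Q=m\,(f\sqrt{D_K})^{-\kappa}.
\end{equation}
For any other pair, with $f'=f(\Lambda')$, our choice gives
\begin{equation}\label{extremal}
\E(\Lambda',B')^\theta\le2\,\E^\theta\max\Bigl(\frac f{f'},\frac{f'}f\Bigr)^{\kappa}\frac{m(B')}m .
\end{equation}
Say that $\Lambda'$ is \emph{reached at cost $d$} if it is obtained from $\Lambda$ by multiplications by $A^\times$ and by passages to sublattices or overlattices, the product of the indices being $d$. By \eqref{extremal} and Lemma \ref{elem}(1), we then have
\begin{equation}\label{cost}
\E(\Lambda',B)\ll\E\,d^{(n-1)\kappa/\theta}=\E\,d^{1/2-\gamma}.
\end{equation}

\begin{Lemma}[Choice of scale]\label{scale}
After replacing $\Lambda$ by a normalized multiple of $\Lambda$ or $\Lambda^\vee$, there are $F\in\mathcal F$ and $t$ such that, with $V=V(\Lambda,t)$:
\begin{enumerate}
\item if $\E\le D^\eta$, then $V\le1$ and $|P(\varphi_\Lambda;F,t)|\ge\E/2$;
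\item if $\E>D^\eta$, then $F=F_0$, $V\ll\E^{-2}$ and $P(\varphi_\Lambda;F_0,t)\gtrsim\E$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (1) follows from duality. For (2), Lemma \ref{geom} and \eqref{meaning} give $\int h^{1/2}d\mu\gg\E$ for some $\mu=\mu_{L_\Lambda,B,t}$.

On the support of $\mu$ we have $h\le D^{O(1)}$. Indeed, for $\Lambda$ normalized, a nonzero vector satisfies $|v_1\cdots v_n|\ge(b\sqrt{D_K})^{-1}$ with $b\le f^n$, and the same applies to the dual. The region where $h$ is less than a small multiple of $\E^2$ contributes at most half of the integral. By dyadic decomposition, there is $T\gg\E^2$ with $\mu(h\ge T)\gtrsim\E T^{-1/2}$.

Passing to the dual if necessary, $\mu(r_1^{-n}\ge T)\gtrsim\E T^{-1/2}$. Rescale $t$ so that $V=1/T$. Then
$$P(\varphi_\Lambda;F_0,t)\ge e^{-\pi}T^{1/2}\mu(r_1^{-n}\ge T)-T^{-1/2}\gtrsim\E.\qedhere$$
\end{proof}

We keep this choice of $\Lambda$, $F$, $t$ and $V$.

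\begin{Lemma}[Removing inherited contributions]\label{linear}
We have
$$\E\lesssim D^{O(\eta)}\,Q\,V^{1/2-\lambda}\,j(\Lambda)^{\kappa-\lambda}.$$
\end{Lemma}
\begin{proof}
For $M\subset\OO$ put $\varphi_M^\times=\varphi_M1_{\OO^\times}$. Then $Z(\varphi_M^\times,\chi,s)=\vol(M)^{1/2}G(M,\chi)$, which we abbreviate to $Z(M)$. We decompose each $P_\chi(\varphi_\Lambda;F,t)$ in three steps.

\emph{Valuations.} For an ideal $\fb=\beta\OO$ put $M=\beta^{-1}(\Lambda\cap\fb)$. Then
$$\varphi_\Lambda1_{\beta\OO^\times}=[\Lambda:\Lambda\cap\fb]^{-1/2}(\varphi_M^\times)^\beta .$$
The sum of these functions over $\fb$ is $\varphi_\Lambda$ almost everywhere. The corresponding sum of the $P_\chi$ converges absolutely, as in Lemma \ref{apriori}.

\emph{Conductors.} Let $\chi$ have conductor $\fc$. Let $\fr$ be the product of the primes of $\OO$ not dividing $\fc$. For $\fd\mid\fr$ put $M_\fd=(M\cap\fd)+\fc$. With $\mu(\fd)$ the M\"obius function,
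$$Z(M)=\prod_{\mathfrak p\mid\fr}(1-\N\mathfrak p^{-1})^{-1}\sum_{\fd\mid\fr}\frac{\mu(\fd)\,Z(M_\fd)}{\bigl([M:M\cap\fd]\,[M_\fd:M\cap\fd]\bigr)^{1/2}}.$$
To check this, let $\chi_\fc$ be the function on $\OO/\fc$ that extends $\chi$ by zero. Then $\chi1_{\OO^\times}=\chi_\fc\sum_{\fd\mid\fr}\mu(\fd)1_\fd$. The function $\chi_\fc$ has the same mean on $M\cap\fd$ as on $M_\fd$. On $M_\fd$, the residues modulo $\fr$ are uniform and independent of those modulo $\fc$.

\emph{Rings.} Discard the $M_\fd$ that contain no unit. In each of the others fix a unit $y$, and let $R$ be the ring generated by $y^{-1}M_\fd$. Let $S'$ be the set of $p\in S$ such that $\chi$ is trivial on $R_p^\times$. Let $M'$ equal $yR$ at $S'$ and $M_\fd$ elsewhere. At $p\in S'$, the character is constant on the units of both lattices, and the units have density at least $2^{-n}$ in $M'_p$. So
$$Z(M_\fd)=C\,[M':M_\fd]^{-1/2}Z(M'),$$
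where $C\lesssim1$ depends only on $M_\fd$ and $S'$.

Altogether, summing over $i=(\fb,\fc,\fd,S')$,
\begin{equation}\label{decomp}
P(\varphi_\Lambda;F,t)=\sum_iC_i\,d_i^{-1/2}\sum_{\chi\in\mathcal Y_i}P_\chi(\varphi_{M_i}^\times;F,t_i).
\end{equation}
Here $|C_i|\lesssim1$ and $t_i=t/\beta$. The lattice $M_i=M'$ is reached at cost $d_i\ge\N\fb^{1/n}$, and $V(M_i,t_i)\le d_iV$. The set $\mathcal Y_i$ consists of the $\chi\in B^\perp$ with the given $\fc$ and $S'$. For each $\fb$ there are $\lesssim1$ indices $i$.

We first bound the inner sums by extremality. The set $\mathcal Y_i$ is defined by $O(|S|)$ conditions, each saying that $\chi$ does or does not lie in a subgroup of $B^\perp$. Its indicator function is thus a signed sum of $\lesssim1$ indicator functions of subgroups. The sum of $P_\chi(\,\cdot\,;F,t_i)$ over a subgroup is the average of $P(\,\cdot\,;F,t_ig)$ over the $g\in C_K^1$ annihilated by that subgroup. Moreover
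$$\varphi_{M_i}^\times=\sum_{\mathfrak e}\mu(\mathfrak e)[M_i:M_i\cap\mathfrak e]^{-1/2}\varphi_{M_i\cap\mathfrak e},$$
with $\mathfrak e$ running over the $\lesssim1$ squarefree ideals. So by \eqref{cost} the $i$th term of \eqref{decomp} is $\lesssim\E d_i^{-\gamma}$.

By \eqref{smooth}, the terms with $d_i>D^\eta$ contribute $\lesssim\E D^{-\gamma\eta/2}$ in total. There are $\lesssim1$ other terms, and the left side of \eqref{decomp} is $\gtrsim\E$ in modulus. Hence some term with $d_i\le D^\eta$ is $\gtrsim\E$ in modulus.

For $\chi\in\mathcal Y_i$, the pair $(M_i,\chi)$ satisfies the hypotheses of Proposition \ref{localbound} at every $p\in S$. So \eqref{termwise}, with $\tau=\lambda$, gives
$$\E\lesssim m\,(d_iV)^{1/2-\lambda}D_K^{-\lambda/2}f(M_i)^{-\kappa}j(M_i)^{\kappa-\lambda}.$$
By Lemma \ref{elem}(1), $f(M_i)\ge fd_i^{1-n}$. At primes not dividing $d_i$, the lattices $M_i$ and $\Lambda$ agree up to a unit. Each local factor of $j$ is at most $p^n$, so $j(M_i)\ge j(\Lambda)d_i^{-n}$. Since $\lambda\ge\kappa$, the lemma follows.
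\end{proof}

\begin{Lemma}[Removing one layer]\label{positive}
Let $\eta$ be small and $\E>D^\eta$. Let $c=c(\Lambda)$, and suppose that $\rad\,c\mid q\mid c$ and $q\ge D^{\sqrt\eta}$. Then $\E^2\lesssim j(\Lambda,q)$.
\end{Lemma}
\begin{proof}
Put
$$\Lambda'=\Lambda+(c/q)\OO,\qquad J=[\Lambda':\Lambda]=j(\Lambda,q),\qquad O=O(\Lambda),\qquad O'=O(\Lambda').$$
The ring $O'$ contains $O$ and $(c/q)\OO$. Put $k=[O':O]$. Then $k(c/q)\OO\subset O$, so $k(c/q)\OO=k(c/q)\OO\Lambda\subset\Lambda$. Hence $k\ge q$.

Let $U$ be the group of elements of $O'^\times$ whose id\`ele class lies in $B$. Let $m_1=[O'^\times:U]$, and let $\ell$ be the number of lattices $u\Lambda$ with $u\in U$. Then
\begin{equation}\label{orbit}
\ell m_1\ge[O'^\times:O^\times]\gtrsim k\ge D^{\sqrt\eta}.
\end{equation}
The group $B'=B\,O'^\times$ has index $m/m_1$. Since $\varphi_{\Lambda'}$ is $O'^\times$-invariant, $\E':=\E(\Lambda',B)$ equals $\E(\Lambda',B')$. So \eqref{extremal} gives
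\begin{equation}\label{Eprime}
\E'^2\ll\E^2\,(k^\kappa/m_1)^{n/(n-1)}.
\end{equation}

\emph{Step 1: the short vectors are not concentrated.}
The functional $\varphi\mapsto I(\varphi;F_0,t)$ is a positive $U$-invariant measure $\omega$ on $A$. For any lattice $M$, writing $V_M=V(M,t)$,
\begin{equation}\label{omega}
\omega(M)=V_M+V_M^{1/2}P(\varphi_M;F_0,t).
\end{equation}
In particular $\omega(\Lambda)\gtrsim V^{1/2}\E$. Let $\nu$ be the probability measure $\omega|_\Lambda/\omega(\Lambda)$. By \eqref{omega} and \eqref{cost},
\begin{equation}\label{spread}
\nu(M)\lesssim[\Lambda:M]^{-\gamma}\qquad\text{for every lattice }M\subset\Lambda.
\end{equation}
For $y\in A$, let $\pi(y)$ be the proportion of $u\in U$ with $uy\in\Lambda$. The function $\pi$ is $U$-invariant and supported in $\Lambda'$. For every $U$-invariant Borel set $\Omega$,
\begin{equation}\label{unfold}
\omega(\Omega\cap\Lambda)=\int_\Omega\pi\,d\omega .
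\end{equation}
We give two bounds for $\pi(y)$ at a $\nu$-typical point.

\emph{Step 2: comparison with the whole unit group.}
Let $y\in\Lambda$ generate the ideal $\fb$. The proportion of $u\in O'$ with $uy\in\Lambda$ is $[O'y+\Lambda:\Lambda]^{-1}$. This is at most $\N\fb/J$, because $O'y\supset(c/q)\fb$. Thus $\pi(y)\lesssim m_1\N\fb/J$.

By \eqref{spread}, Lemma \ref{elem}(2) and \eqref{smooth}, the $y$ with $\N\fb>D^\eta$ have $\nu$-measure $o(1)$. So $\pi\le D^{2n\eta}m_1/J$ with $\nu$-probability $1-o(1)$.

\emph{Step 3: $n-1$ samples nearly determine the lattice.}
We claim that
$$\pi\le\pi_0:=D^{2n\eta}\ell^{-1/(n-1)}$$
with $\nu$-probability at least $1/2$.

The $\Z_S$-module $\Lambda$ is free of rank $n$ and contains $q\Lambda'=q\Lambda+c\OO$. For $p\mid q$ we have $q\Lambda'\not\subset p\Lambda$, by minimality of $c$. At the other primes of $S$, the two lattices agree. So $q\Lambda'$ contains a vector $y_0$ belonging to a basis of $\Lambda$.

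Draw $y_1,\dots,y_{n-1}$ independently from $\nu$. Suppose that $y_0,\dots,y_{i-1}$ span a submodule of finite index in a direct summand $N$ of rank $i$. Let $a_i$ be the largest integer composed of primes in $S$ such that $y_i\in N+a_i\Lambda$. Since $[\Lambda:N+a\Lambda]\ge a$, it follows from \eqref{spread} and \eqref{smooth} that, with probability $1-o(1)$, $a_i$ exists and is at most $D^\eta$. By induction, with probability $1-o(1)$,
\begin{equation}\label{generate}
[\Lambda:q\Lambda'+\Z y_1+\dots+\Z y_{n-1}]\le a_1\cdots a_{n-1}\le D^{n\eta}.
\end{equation}

Suppose the claim fails. Let $\mathcal A\subset\Lambda^{n-1}$ be the set of tuples that satisfy \eqref{generate} and have all $\pi(y_i)>\pi_0$. Then $\nu^{n-1}(\mathcal A)\gg1$. By \eqref{unfold}, $\bar\nu=\pi\omega/\omega(\Lambda)$ is a $U$-invariant probability measure. For every $u\in U$,
$$\bar\nu^{n-1}(u\mathcal A)=\bar\nu^{n-1}(\mathcal A)\gg\pi_0^{n-1}.$$
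Choose one $u$ for each of the $\ell$ lattices $u\Lambda$. A tuple in $u\mathcal A$ generates, together with $q\Lambda'$, a sublattice of $u\Lambda$ of index at most $D^{n\eta}$. A lattice has $O(D^{n^2\eta})$ overlattices of such index. So each tuple lies in $O(D^{n^2\eta})$ of the chosen sets, and $\ell\pi_0^{n-1}\ll D^{n^2\eta}$. This is false, since $2n(n-1)>n^2$. The claim follows.

\emph{Step 4: conclusion.}
Put $\pi_1=\min(1,\pi_0,D^{2n\eta}m_1/J)$ and $\Omega=\{y\in\Lambda':\pi(y)\le\pi_1\}$. By Steps 2 and 3, $\nu(\Omega)\ge1/3$. By \eqref{unfold} and \eqref{omega},
$$V^{1/2}\E\lesssim\omega(\Lambda)\le3\pi_1\omega(\Lambda')\le3\pi_1\bigl(VJ+(VJ)^{1/2}\E'\bigr).$$
Hence $\E\lesssim V^{1/2}J+\pi_1J^{1/2}\E'$. Now $\pi_1^2J\le D^{4n\eta}m_1\ell^{-1/(n-1)}$. So \eqref{Eprime} and \eqref{orbit} give
$$\pi_1^2J\E'^2\ll D^{4n\eta}\E^2\Bigl(\frac{k^{n\kappa}}{\ell m_1}\Bigr)^{\frac1{n-1}}\lesssim\E^2D^{4n\eta-\frac{2\gamma}{n-1}\sqrt\eta}.$$
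For small $\eta$ the last exponent is negative. Therefore $\E\lesssim V^{1/2}J\ll J/\E$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
We prove \eqref{goal}. If $\E\le D^\eta$, then $\E^\theta\le D^\eta\E$, and Lemma \ref{linear} suffices because $V\le1$.

Let $\E>D^\eta$, so that $V\ll\E^{-2}$. Since $\theta<2-2\kappa$, it is enough to show that
\begin{equation}\label{last}
\E^{2-2\kappa}\lesssim D^{O(\sqrt\eta)}Q.
\end{equation}
If $c<D^{\sqrt\eta}$, then $f\le D^{n\sqrt\eta}$, and \eqref{last} follows from Lemma \ref{apriori} with $\tau=\kappa$.

Otherwise let $q$ be the least integer with $\rad\,c\mid q\mid c$ and $q\ge D^{\sqrt\eta}$. Either $q=\rad\,c$, or $q\le D^{2\sqrt\eta}$. In both cases $j(\Lambda,q)\le D^{2n\sqrt\eta}j(\Lambda)$. So Lemma \ref{positive} gives $j(\Lambda)\gtrsim D^{-2n\sqrt\eta}\E^2$. Inserting this into Lemma \ref{linear},
$$\E\lesssim D^{O(\sqrt\eta)}\,Q\,\E^{-1+2\lambda}\,\E^{2\kappa-2\lambda},$$
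which is \eqref{last}. \qed

\section{Proof of Theorem \ref{main} and Theorem \ref{counter}}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
Let $D_i$ and $m_i$ be the discriminant and index of $Y_i$. By \eqref{volume}, $m_i\le D_i^{1/2-\alpha+o(1)}$. Taking $\kappa$ close to $\kappa_n$ in Theorem \ref{siegel}, we find
\begin{equation}\label{limit}
\mu_{Y_i}(E_F)\to\int F\qquad\text{for every Schwartz function }F.
\end{equation}
For an invertible ideal, the normalized lattice $\Lambda_0$ has $b(\Lambda_0)=f_0$. Lemma \ref{apriori} with $V=1$ then bounds the error by $m_iD_i^{-\tau/2+o(1)}$, for any $\tau<\min(1/n,\delta)$. So \eqref{limit} also holds in the range stated for invertible ideals.

The rest of the argument is that of \cite{ELMV3}. Take $F\ge0$ to be a bump function majorizing the ball of radius $r$ about $0$. By \eqref{limit}, $\limsup_i\mu_{Y_i}(r_1\le r)\ll r^n$. Mahler's criterion gives (1).

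Next let $x$ lie in a compact set $\Omega\subset X_n$, and let $v\in x$ be a shortest nonzero vector. Every lattice within distance $r$ of $x$ has a nonzero vector within $O_\Omega(r)$ of $v$. A bump function at $v$ shows that the ball of radius $r$ about $x$ has $\mu$-measure $O_\Omega(r^n)$.

Fix $a\in H$ with distinct positive entries and a small neighbourhood $\mathcal B$ of the identity. For some $\sigma>0$ depending only on $a$, the set $\mathcal B_N=\bigcap_{|k|\le N}a^{-k}\mathcal Ba^k$ lies within $O(e^{-\sigma N})$ of a bounded subset of $H$. Since $\dim H=n-1$, it is covered by $O(e^{(n-1)\sigma N})$ balls of radius $e^{-\sigma N}$. Hence
$$\mu(x\mathcal B_N)\ll_\Omega e^{-\sigma N}\qquad(x\in\Omega).$$
An $H$-invariant probability measure with such a bound on every compact set has positive entropy for $a$ \cite[\S3]{ELMV1}. The bound passes to any measure dominated by a multiple of $\mu$. So the ergodic components of $\mu$ of zero entropy have total mass zero.

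By the theorem of Einsiedler, Katok and Lindenstrauss (\cite{EKL}, in the form \cite[Theorem 2.5]{ELMV3}), an ergodic $H$-invariant probability measure of positive entropy on $X_n$, $n\ge3$, is the invariant measure on a periodic orbit of a reductive group strictly containing $H$. It is Haar measure if $n$ is prime. This gives (2) and (3). \qed

\subsection{Proof of Theorem \ref{counter}}
Fix a small $\eps>0$ and a prime $p\equiv1\pmod n$. Let $t\to\infty$ through integers exactly divisible by $p$, and put
$$P_t(T)=\prod_{i=0}^{n-1}(T-it)-1 .$$
This polynomial is irreducible. Indeed, if $P_t=gh$ with $g,h$ monic, integral and nonconstant, then $g+h$ has degree less than $n$ and vanishes at the $n$ points $it$, which is absurd.

For large $t$ the roots are real, and they can be numbered so that $|\xi_j-jt|\asymp t^{1-n}$ for $0\le j<n$. Let $\xi$ be a root and $R=\Z[\xi]$. Then $\disc\,R=\Delta^2$ with $\Delta\asymp t^{n(n-1)/2}$. Choose a power $q$ of $p$ with $q\asymp\Delta^{1-\eps}$. Let $Y$ be the orbit of the order $O=\Z+qR$, so that
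$$\disc(Y)=\Delta^2q^{2(n-1)}.$$

\emph{The orbit is large.}
As $P_t\equiv T^n-1\pmod p$, we have $R\otimes\Z_p=\Z_p^n$. The $p$-adic roots $\xi^{(j)}$ are units, distinct modulo $p$. For $1\le i<n$, the element $u_i=1-it/\xi$ is a unit of $R$ congruent to $1$ modulo $p$, hence of norm $1$. Its $p$-adic logarithms are
$$\log u_i^{(j)}=-\sum_{k\ge1}i^k\cdot\frac{t^k}k\cdot(\xi^{(j)})^{-k}.$$
The valuation of $t^k/k$ is $k$ for $k<n$, and at least $n$ for $k\ge n$. Expand $\det(\log u_i^{(j)})_{1\le i,j<n}$ by the Cauchy--Binet formula. The term indexed by $\{1,\dots,n-1\}$ has valuation $n(n-1)/2$, since its two Vandermonde factors are units. All other terms have larger valuation. So the determinant has valuation $n(n-1)/2$.

Suppose that $\prod u_i^{a_i}\in O$. Its $n$ logarithms are congruent modulo $q$ and have sum zero. As $p\nmid n$, they are all divisible by $q$. Hence
$$[R^\times:O^\times]\ge p^{-n(n-1)/2}q^{n-1}.$$
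Regulators are bounded below in fixed degree, so
$$\vol(Y)\gg q^{n-1}\asymp\disc(Y)^{\beta},\qquad \beta=\frac{n-1}{2(n-1)+2/(1-\eps)}.$$
For small $\eps$ we have $\beta>\alpha$.

\emph{Mass escapes.}
The units $\xi-it$ satisfy $\log|\xi_j-it|=(1-n\delta_{ij})\log t+O(1)$. So every point of the hyperplane $\mathfrak h=\{y\in\R^n:\sum y_j=0\}$ is within $O(\log t)$ of the lattice $\log|R^\times|$.

For each $u\in R^\times$ the order $O$ contains $qu$. Its rescaling $x\in X_n$ therefore contains $ru$, where $r=(q/\Delta)^{1/n}\asymp\Delta^{-\eps/n}$. If $y\in\mathfrak h$ satisfies
$$\bigl\|y+\log|u|\bigr\|_\infty\le\tfrac12\log(1/r),$$
then $x\exp(y)$ contains a nonzero vector of length $O(r^{1/2})$. These conditions define balls of radius $\gg\eps\log t$ about all the points of $\log|R^\times|$. The union of the balls has density at least $c(n,\eps)>0$ in $\mathfrak h$. Since $r\to0$, every weak$^*$ limit of the $\mu_Y$ has mass at most $1-c(n,\eps)$. \qed

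\appendix
\section{Recollections on zero-free half-planes}\label{app}

\begin{Lemma}\label{lindelof}
Fix $0<\tau<\delta$. For $\chi\in B_0^\perp$ and $\Re s=1-\tau$ we have $L^S(s,\chi)\ll_\eps(D(1+|s|))^\eps$. Moreover $\rho_S\gtrsim1$.
\end{Lemma}
\begin{proof}
The zeta function of the class field of $\chi$ is the product of the $L$-functions of the powers of $\chi$. So Theorem \ref{qrh} shows that $L(s,\chi)\ne0$ for $\Re s>1-\delta$. Put $\mathcal L(s)=L(s,\chi)$ for $\chi\ne1$, and $\mathcal L(s)=\frac{s-1}{s+1}\zeta_K(s)$ for $\chi=1$. The conductor is $D^{O(1)}$.

We now follow Littlewood's argument \cite[\S14.2]{Tit}. The convexity bound and the Borel--Carath\'eodory inequality give $\log\mathcal L(s)\ll\log(D(1+|s|))$ in any half-plane slightly smaller than the zero-free one. Also $\log\mathcal L$ is bounded in any half-plane $\Re s\ge\sigma_0>1$. The three circles theorem then gives
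$$\log\mathcal L(s)\ll\bigl(\log(D(1+|s|))\bigr)^{\vartheta}\qquad(\Re s\ge1-\tau)$$
for some $\vartheta<1$ depending on $\tau$ and $\delta$. The omitted Euler factors contribute a factor between $C^{-|S|}$ and $C^{|S|}$. Both assertions follow.
\end{proof}

\end{document}
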